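\documentclass[11pt]{article}

\usepackage{times}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}

\newcommand{\RR}{\mathbb{R}}
\def\F{\mathcal F}
\def\T{\mathcal T}

\title{On computing the maxima of $n$ points in $d$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that for any fixed $d \geq 4$, the maxima of $n$ points in $\RR^d$
can be computed deterministically in
$O(n \log^{\lfloor d/2 \rfloor -1}{n} \, (\log\log{n})^{d-2})$ time.
Since 1975, the worst-case bounds for this problem have grown by one
logarithmic factor per dimension, the best being $O(n \log^{d-3}{n})$.
Our algorithm spends about one such factor for every two dimensions, and is
asymptotically faster for all $d \geq 5$. With $O(k)$ additional time, we
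can also report all $k$ dominating pairs between two sets of $n$ points
(in expectation, if $d$ is odd).

The same method settles the exponent of the logarithm in Zarankiewicz's
problem for dominance graphs, also known as graphs of Ferrers dimension at
most $d$. For fixed $d \geq 4$ and $t \geq 2$, the maximum number of edges
in such a graph with $n$ vertices on each side and no $K_{t,t}$ is
$n \log^{\lfloor d/2 \rfloor -1+o(1)}{n}$.
\end{abstract}

\section{Introduction}

For two points $p,q \in \RR^d$, write $p \leq q$, and say that $q$
\emph{dominates} $p$, if $p_i \leq q_i$ for $i=1,\ldots,d$. The
\emph{maxima} of a set $S$ of $n$ points are the points of $S$ that are
dominated by no other point of $S$. More generally, an \emph{instance}
$(P,Q)$ consists of a set $P$ of red points and a set $Q$ of blue points,
which may coincide, and its \emph{size} is $|P|+|Q|$. A \emph{dominating
pair} is a pair $(p,q) \in P \times Q$ with $p \leq q$. These pairs are the
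edges of the bipartite \emph{dominance graph} of the instance. In
\emph{dominance detection} we have to find all blue points that dominate
some red point, and in \emph{dominance reporting} we have to list all
dominating pairs.

Divide-and-conquer solves these problems at the price of one logarithmic
factor per dimension. Here we show that this price is not necessary: the
exponent of the logarithm can be halved.

We begin with some conventions. The dimension $d$ is fixed, and the
constants in the asymptotic notation may depend on it. Logarithms are in
base $2$, and boxes are axis-parallel. A \emph{subinstance} of $(P,Q)$ is a
pair $(P',Q')$ with $P' \subseteq P$ and $Q' \subseteq Q$. An instance of
size $n$ is \emph{normalized} if in every coordinate its points take the
values $0,1,\ldots,n-1$, each once. Any instance can be normalized in
$O(n \log{n})$ time without changing its dominance graph: replace the
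coordinates by their ranks, with red before blue in case of a tie. After
this step our algorithms run on a standard RAM with words of
$\Theta(\log{n})$ bits.

Finding the maxima is among the first problems studied in computational
geometry. The maxima form the Pareto front in multi-objective optimization,
and the skyline in databases~\cite{BKS01}. In 1975, Kung, Luccio and
Preparata~\cite{KLP75} gave an $O(n \log^{d-2}{n})$ time algorithm for
$d \geq 3$, and an $\Omega(n \log{n})$ lower bound on the number of
comparisons; see also Bentley~\cite{B80}. In 1984, Gabow, Bentley and
Tarjan~\cite{GBT84} obtained $O(n \log^{d-3}{n} \log\log{n})$ time for
$d \geq 4$. In 2011, Chan, Larsen and P\u{a}tra\c{s}cu~\cite{CLP11} removed
the $\log\log{n}$ factor using randomization, and also reported all $k$
dominating pairs in $O(n \log^{d-3}{n}+k)$ expected time. Their method was
derandomized by Afshani, Chan and Tsakalidis~\cite{ACT14}. To our
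knowledge, the exponent $d-3$ has not been lowered since 1984.

In the related online problem, the queries arrive one at a time. For
orthogonal range reporting on a pointer machine, Nekrich and
Rahul~\cite{NR23} obtained $O(\log^{d-3}{n} \log\log{n}+k)$ query time with
$O(n \log^d{n})$ space, and Afshani, Arge and Larsen~\cite{AAL10} proved a
lower bound with exponent $\lfloor d/2 \rfloor -1$ on the query time when
the space is $n \log^{O(1)}{n}$. Fast queries alone do not suffice for our
problems, where the work spent on the red points counts as much as the work
spent on the blue points.

On the combinatorial side, let $z_d(n,t)$ be the maximum number of edges in
a $K_{t,t}$-free dominance graph of at most $n$ red and at most $n$ blue
points in $\RR^d$. Dominance graphs are the bipartite graphs defined by a
conjunction of $d$ inequalities $f_i(x) \leq g_i(y)$. For example, the
incidence graph of points and polytopes whose outer facet normals come from
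a fixed set of $d$ vectors is of this kind. Basit et~al.~\cite{BCSTT21}
proved that $z_d(n,t)$ is $n \log^{O(d)}{n}$ for fixed $t$. It is known
that $z_3(n,t)=O(tn)$ \cite{CH23,COZ25}. For larger $d$, the upper bound of
Chan and Har-Peled~\cite{CH23} has exponent $d-3$, up to lower-order terms,
while a construction of Chazelle~\cite{Ch90} gives a lower bound with
exponent $\lfloor d/2 \rfloor -1$. The two differ for every $d \geq 5$.

Our starting point is an idea from the algorithm of Dumitrescu and
Jiang~\cite{DJ09} for the largest empty box: canonical boxes come in only
$O(\log^d{n})$ shapes, each shape has its own grid, and the grids can be
treated one at a time. We apply a simple peeling argument in each grid, and
obtain a tree of canonical boxes in which any axis-parallel line crosses at
most one cut per shape. In~\cite{DJ09} the number of shapes multiplies the
running time. Here only its \emph{logarithm} does, and as a result one
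coordinate out of every two is removed almost for free. The peeling argument
itself is known: Engel et~al.~\cite{EMPR20} used it to prove a projection
inequality for antichains.

\paragraph{Our results.}
\begin{description}
\item[(I)] In Section~\ref{sec:boxes} we prove a decomposition theorem.
Apart from some pairs that are easy to deal with, the dominating pairs of an
instance in $\RR^d$ are covered by instances in $\RR^{d-2}$, and each point
of either color occurs in only $O(\log{n} \, (\log\log{n})^2)$ of them.

\item[(II)] In Section~\ref{sec:maxima} we solve dominance detection and the
maxima problem deterministically in
$O(n \log^{\lfloor d/2 \rfloor -1}{n} \, (\log\log{n})^{d-2})$ time. This
improves on $O(n \log^{d-3}{n})$ for every $d \geq 5$. For $d=5$ the bound
is $O(n \log{n} \, (\log\log{n})^3)$. We do not prove a matching lower bound
on the running time.

\item[(III)] In Appendix~\ref{sec:report} we extend the bound to dominance
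reporting, with an additive term $O(k)$. We also give applications to nested
boxes and to bichromatic closest pairs in the $L_\infty$ metric.

\item[(IV)] In Appendix~\ref{sec:count} we determine $z_d(n,t)$, for all
fixed $d \geq 4$ and $t \geq 2$, up to a power of $\log\log{n}$. The exponent
$\lfloor d/2 \rfloor -1$ of Chazelle's construction is the correct one.
\end{description}

\section{Dominating pairs and canonical boxes}\label{sec:boxes}

In this section $(P,Q)$ is a normalized instance of size $n \geq 2$ in
$\RR^d$, $d \geq 3$, and
$$ L=\max\{2,\lceil \log{n} \rceil\}. $$
Every coordinate of a point is written as a string of $L$ bits, the most
significant bit first.

\begin{theorem} \label{T1}
Let $K \geq 1$ be an integer. In $O(n L \log^2{L})$ time one can compute a
partition of $P \cup Q$ into parts, each labeled \emph{small} or
\emph{high}, and a family $\F$ of subinstances, with the following
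properties.
\begin{enumerate}
\item[{\rm (a)}] A small part has fewer than $K$ red points or fewer than
$K$ blue points. A high part has at least $K$ blue points, and there are $K$
points of $P$ that are dominated by all of them.
\item[{\rm (b)}] Each $(P',Q') \in \F$ comes with two coordinates $a \neq i$
such that $p_a<q_a$ and $p_i<q_i$ for all $p \in P'$ and $q \in Q'$.
\item[{\rm (c)}] A dominating pair whose points are in different parts
occurs in at least one and at most $d-1$ members of $\F$. A dominating pair
whose points are in the same part occurs in none.
\item[{\rm (d)}] Each point occurs in $O(L \log^2{L})$ members of $\F$.
\end{enumerate}
\end{theorem}

By (b), deleting the coordinates $a$ and $i$ does not change the dominance
graph of $(P',Q')$. We therefore regard the members of $\F$ as instances in
$\RR^{d-2}$. They will be delivered in normalized form.

\subsection{A tree of large canonical boxes}\label{subsec:tree}

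\paragraph{Shapes and grids.}
For $s \in \{0,1,\ldots,L\}$, a \emph{canonical interval of level $s$} is an
interval $[u2^{L-s},(u+1)2^{L-s})$, where $u$ is an integer and
$0 \leq u<2^s$. Two coordinates lie in the same such interval exactly when
their first $s$ bits agree. A \emph{canonical box} is a product of $d$
canonical intervals, and its \emph{shape} is the vector $(s_1,\ldots,s_d)$
of their levels. The canonical boxes of one shape are the cells of a grid on
$U=[0,2^L)^d$. A \emph{row in direction $a$} of this grid is a maximal set
of cells that differ only in their $a$th interval. A cell $C$ is
\emph{above} a cell $C'$ of the same grid if, in each of the $d$
coordinates, the interval of $C$ comes strictly after that of $C'$.

The first lemma is the peeling argument mentioned in the introduction;
compare~\cite{EMPR20}.

\begin{lemma} \label{L1}
Any set $Z$ of cells of one grid can be partitioned into sets
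$Z_1,\ldots,Z_d,Z_*$ such that every row in direction $a$ contains at most
one cell of $Z_a$, for $a=1,\ldots,d$, and every cell of $Z_*$ is above some
cell of $Z$.
\end{lemma}
\begin{proof}
Put $W_0=Z$. For $a=1,\ldots,d$ in turn, let $Z_a$ consist of the first cell
of $W_{a-1}$ in each row in direction $a$ that has such a cell, and put
$W_a=W_{a-1} \setminus Z_a$. Let $Z_*=W_d$. From any cell of $W_a$ we can
move to a cell of $W_{a-1}$ that comes strictly earlier in coordinate $a$
and is the same in all other coordinates. Start at $C \in Z_*$ and make such
a move for $a=d,d-1,\ldots,1$. We arrive at a cell of $Z$, and $C$ is above
it.
\end{proof}

\paragraph{The tree.}
Call a canonical box \emph{large} if it contains at least $K$ red points and
at least $K$ blue points. A large box contains two points that differ in
every coordinate, so its shape lies in $\{0,1,\ldots,L-1\}^d$, and it can be
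halved in any direction into two canonical boxes.

We grow a binary tree $\T$ of canonical boxes from the root $U$, one depth
at a time. A node of shape $(s_1,\ldots,s_d)$ will have depth
$s_1+\cdots+s_d$, so all nodes of one shape appear at the same time. The
nodes of the current depth that are not large become \emph{small leaves}.
For each shape that occurs at this depth, apply Lemma~\ref{L1} to the set
$Z$ of all large nodes of that shape. The nodes in $Z_*$ become \emph{high
leaves}. A node in $Z_a$ is given the \emph{direction} $a$, and its two
children are obtained by halving its $a$th interval.

The parts in Theorem~\ref{T1} are the point sets of the nonempty leaves,
with the labels of those leaves. A high leaf is large and is above another
large box, so property (a) holds.

\begin{lemma} \label{L2}
The tree $\T$ has depth at most $dL$ and can be constructed in $O(nL)$ time.
A line parallel to the $a$th axis meets at most $L^d$ internal nodes of
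direction $a$.
\end{lemma}
\begin{proof}
The bound on the depth follows from the range of the shapes. The nodes of
one depth are disjoint, so at most $n/2$ of them are large. Counting the
points in these nodes and distributing them to the children takes $O(n)$
time. Round $a$ in the proof of Lemma~\ref{L1} is carried out for all shapes
of this depth together: sort the remaining large nodes by shape, then by row
in direction $a$, and then by position in the row. The keys consist of
$O(1)$ integers of magnitude $O(n)$, so radix sort takes $O(n)$ time.

The cells of a grid that meet a line parallel to the $a$th axis belong to
one row in direction $a$. By Lemma~\ref{L1}, at most one of them is an
internal node of direction $a$. The internal nodes have at most $L^d$
different shapes.
\end{proof}

\subsection{Removing two coordinates at once}\label{subsec:two}

The nodes that contain a given point form a path from the root to a leaf.
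If two points lie in different leaves, we call the last common node of their
paths their \emph{splitting node}.

If a dominating pair has a splitting node of direction $a$, then its
comparison in coordinate $a$ is decided at that node. Making one subinstance
per node would thus remove one coordinate, using $O(L)$ copies of each
point, and removing a second coordinate in the usual way would cost another
factor of $L$. We instead classify the pairs by the number of further bits
needed to decide a second coordinate. When we allow $2^r$ further bits, we
can also merge about $2^r$ consecutive nodes of a path, and the two effects
cancel. Lemma~\ref{L2} ensures that coordinate $a$ remains cheap after the
merging.

\paragraph{Rounded levels.}
For integers $s,r \geq 0$, let
$$ s^{(r)}=2^r \left\lfloor \frac{s}{2^r} \right\rfloor +2^r-1 $$
be the number obtained from $s$ by setting its $r$ least significant bits
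to $1$. The following facts are clear from this description.

\begin{observation} \label{O1}
We have $s^{(0)}=s$, $(s^{(r)})^{(r+1)}=s^{(r+1)}$, and
$$ 2^r-1 \leq s^{(r)} \leq s^{(r+1)} \leq s^{(r)}+2^r. $$
\end{observation}

\paragraph{Blocks and groups.}
Fix a direction $a$ and an integer $r$ with $0 \leq r \leq \log{L}$. The
\emph{rounded shape} of a node of shape $(s_1,\ldots,s_d)$ is
$$ \sigma=(\sigma_j)_{j \neq a}, \quad {\rm where\ } \sigma_j=s_j^{(r)}. $$
Delete every edge of $\T$ whose two ends have different rounded shapes. The
remaining subtrees are the \emph{blocks} for $(a,r)$. The two children of a
node have the same shape, so either both or neither belong to the block of
their parent. Both do if the parent has direction $a$. A node with no child
in its own block is an \emph{exit} of that block. Every point in the root
box of a block lies in exactly one exit of the block.

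Consider a block $B$ whose rounded shape satisfies $\sigma_j<L$ for all
$j \neq a$; the other blocks are not used. Partition the points in the root
box of $B$ into \emph{groups}: two points are in the same group if, for
every $j \neq a$, their $j$th coordinates agree in the first $\sigma_j$
bits.

\begin{lemma} \label{L3}
For fixed $a$ and $r$, each point belongs to at most $dL/2^r$ groups.
\end{lemma}
\begin{proof}
A point belongs to at most one group for each block on its path. The levels
never decrease along the path, and whenever the path enters a new block, one
of the $d-1$ integers $\lfloor s_j/2^r \rfloor$, $j \neq a$, increases.
These integers lie between $0$ and $L/2^r$. Since $2^r \leq L$, the number
of blocks on the path is at most $1+(d-1)L/2^r \leq dL/2^r$.
\end{proof}

\begin{lemma} \label{L4}
Let $G$ be a group of a block $B$. If two points of $G$ lie in different
exits of $B$, then their splitting node belongs to $B$ and has direction
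$a$. At most $L^d+1$ exits of $B$ contain points of $G$.
\end{lemma}
\begin{proof}
Let $x,y \in G$ lie in different exits. Their splitting node $C$ is the
lowest common ancestor of these exits, so $C$ and its two children belong to
$B$. Let $(s_1,\ldots,s_d)$ be the shape of $C$, and suppose that $C$ has a
direction $j \neq a$. Its children have level $s_j+1$ in coordinate $j$, and
hence
$$ s_j+1 \leq (s_j+1)^{(r)}=\sigma_j. $$
Then $x_j$ and $y_j$ agree in their first $s_j+1$ bits, so $x$ and $y$ lie
in the same child of $C$. This contradiction proves the first statement.

Fix $x \in G$, and consider the line through $x$ parallel to the $a$th axis.
A node of $B$ has level at most $\sigma_j$ in each coordinate $j \neq a$.
If it contains a point of $G$, its $j$th interval therefore contains $x_j$
for all $j \neq a$, so it meets the line. Now the paths from the root of $B$
to the exits containing points of $G$ form a binary tree. By the first
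statement, the nodes with two children in this tree have direction $a$. All
of them meet the line, so by Lemma~\ref{L2} there are at most $L^d$ of them.
Hence this tree has at most $L^d+1$ leaves.
\end{proof}

By Lemma~\ref{L4}, the exits that contain points of $G$ have pairwise
disjoint $a$th intervals. Number them $0,1,2,\ldots$ in increasing order of
these intervals, and for $x \in G$ let $\rho(x)$ be the number of the exit
containing $x$. For $x,y \in G$ we then have
\begin{equation} \label{E1}
\rho(x)<\rho(y) \quad \Longleftrightarrow \quad
\mbox{$x$ and $y$ lie in different exits, and $x_a<y_a$.}
\end{equation}
We write $\rho(x)$ as a string of $\beta$ bits, where
\begin{equation} \label{E2}
\beta=\lceil \log(L^d+1) \rceil =O(\log{L}).
\end{equation}
This is the only way in which the number of shapes enters our bounds.

\paragraph{The subinstances.}
Let $G$ be a group for $(a,r)$, in a block of rounded shape $\sigma$. Choose
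a coordinate $i \neq a$ and two bit strings $u$ and $v$, possibly empty,
whose lengths satisfy
\begin{equation} \label{E3}
\sigma_i \leq |u| < \min\{\sigma_i^{(r+1)},L\}, \qquad |v|<\beta.
\end{equation}
Define
\begin{align*}
P' &= \{p \in P \cap G : \mbox{$p_i$ begins with $u0$, and
$\rho(p)$ begins with $v0$}\}, \\
Q' &= \{q \in Q \cap G : \mbox{$q_i$ begins with $u1$, and
$\rho(q)$ begins with $v1$}\}.
\end{align*}
The family $\F$ has one member $(P',Q')$ for each choice of $a,r,G,i,u,v$
for which both sets are nonempty. If $p \in P'$ and $q \in Q'$, then
$p_i<q_i$ and $\rho(p)<\rho(q)$. By~\eqref{E1} also $p_a<q_a$, so property
(b) holds. The next two lemmas give properties (c) and (d).

\begin{lemma} \label{L5}
A dominating pair whose points lie in different leaves of $\T$ occurs in at
least one and at most $d-1$ members of $\F$. No other dominating pair occurs
in a member of $\F$.
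\end{lemma}
\begin{proof}
Let $(p,q)$ be a dominating pair, and let $\ell_j$ be the length of the
longest common prefix of $p_j$ and $q_j$. Since the instance is normalized,
$p_j<q_j$ and $\ell_j \leq L-1$ for all $j$.

Suppose first that $p$ and $q$ lie in different leaves. Let their splitting
node $C$ have direction $a$ and shape $(s_1,\ldots,s_d)$. Both points lie in
$C$, so the condition
\begin{equation} \label{E4}
s_j^{(r)} \leq \ell_j \quad \mbox{for all $j \neq a$}
\end{equation}
holds for $r=0$. By Observation~\ref{O1}, it implies $2^r-1 \leq L-1$. Let
$r$ be the largest integer satisfying~\eqref{E4}. Then
$0 \leq r \leq \log{L}$, and for some $i \neq a$,
\begin{equation} \label{E5}
\ell_i<s_i^{(r+1)}.
\end{equation}
Let $B$ be the block for $(a,r)$ that contains $C$. By~\eqref{E4}, this
block is used, and $p$ and $q$ belong to the same group $G$ of $B$. Since
$C$ has direction $a$, both of its children belong to $B$. Thus $p$ and $q$
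lie in different exits, and $\rho(p)<\rho(q)$ by~\eqref{E1}. Let $u$ be the
longest common prefix of $p_i$ and $q_i$, and let $v$ be that of $\rho(p)$
and $\rho(q)$. Since $\sigma_i^{(r+1)}=s_i^{(r+1)}$, inequalities
\eqref{E4} and~\eqref{E5} give~\eqref{E3}. The pair occurs in the
subinstance defined by $a,r,G,i,u,v$.

Conversely, suppose that $(p,q)$ occurs in the subinstance defined by some
choice $a,r,G,i,u,v$, and let $B$ be the block of $G$. The two points lie in
different exits of $B$, and hence in different leaves of $\T$. By
Lemma~\ref{L4}, their splitting node $C$ belongs to $B$ and has direction
$a$. In particular, the pair determines $a$. Let $(s_1,\ldots,s_d)$ be the
shape of $C$. Then \eqref{E4} holds because $p,q \in G$, and \eqref{E5}
holds because $\ell_i=|u|$. Since $s_i^{(r)}$ is nondecreasing in $r$, it
follows that $r$ is the largest integer satisfying~\eqref{E4}. So the pair
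determines $r$, and then also $B$, $G$ and $v$. Each of the $d-1$ possible
values of $i$ determines $u$.
\end{proof}

\begin{lemma} \label{L6}
Each point occurs in $O(L \log^2{L})$ members of $\F$.
\end{lemma}
\begin{proof}
Fix a point $x$ and a pair $(a,r)$. Given a group containing $x$ and a
coordinate $i$, the strings $u$ and $v$ must be prefixes of $x_i$ and
$\rho(x)$, so they are determined by their lengths. By~\eqref{E3} and
Observation~\ref{O1}, there are at most $2^r$ lengths for $u$ and $\beta$
lengths for $v$. By Lemma~\ref{L3}, the number of choices for $G,i,u,v$ is
at most
\begin{equation} \label{E6}
\frac{dL}{2^r} \cdot (d-1) \cdot 2^r \cdot \beta \leq d^2 L \beta.
\end{equation}
There are at most $d(\log{L}+1)$ pairs $(a,r)$, and the lemma follows
from~\eqref{E2}.
\end{proof}

\paragraph{Completing the proof of Theorem~\ref{T1}.}
It remains to compute $\F$. For each pair $(a,r)$ and each point $x$, walk
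along the path of $x$. At each exit of a used block, write a record with
$a$, $r$, the root of the block, the prefixes that identify the group of
$x$, the left endpoint of the $a$th interval of the exit, and $x$ itself.
This takes $O(nL\log{L})$ time in total. Sorting the records yields the
groups and the numbers $\rho(x)$.

Next, for each point, go through the choices counted in~\eqref{E6}. Write a
record whenever the two bits following $u$ and $v$ are both $0$, for a red
point, or both $1$, for a blue point. Sorting these $O(nL\log^2{L})$ records
by $a,r,G,i,u,v$ yields the members of $\F$. One more sort for each
coordinate, by member and then by value, normalizes them. Every record
consists of $O(1)$ integers of magnitude $n^{O(1)}$, so radix sort handles
$M$ records in $O(M+n)$ time. Together with Lemma~\ref{L2}, this gives the
stated running time. \qed

\section{A faster algorithm for finding the maxima}\label{sec:maxima}

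\begin{theorem} \label{T2}
For any fixed $d \geq 4$, dominance detection for an instance of size $n$ in
$\RR^d$ can be solved deterministically in
$$ O\left(n \log^{\lfloor d/2 \rfloor -1}{n} \cdot
(\log\log{n})^{d-2}\right) $$
time. The maxima of $n$ points in $\RR^d$ can be computed within the same
bound.
\end{theorem}

\paragraph{Parameters.}
We normalize the input, and use Theorem~\ref{T1} with $K=1$. From now on $L$
refers to the size $n$ of the original input. The instances that arise in
the recursion have sizes $m \leq n$. For each of them, Theorem~\ref{T1}
takes $O(mL\log^2{L})$ time and yields subinstances of total size
$O(mL\log^2{L})$. For $j \geq 2$, put
\begin{equation} \label{E7}
\Phi_j=L^{\lfloor j/2 \rfloor -1} (\log{L})^{j-2}.
\end{equation}
Thus $\Phi_2=1$, $\Phi_3=\log{L}$, and
$\Phi_j=L\log^2{L} \cdot \Phi_{j-2}$ for $j \geq 4$.

\paragraph{Outline of the algorithm.}
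The algorithm marks the blue points that dominate a red point. In dimension
$2$ or $3$ it uses a sweep. In higher dimensions it computes the
decomposition of Theorem~\ref{T1}, marks all blue points in high parts, and
calls itself on each member of $\F$, in dimension smaller by two. A point
marked in any call stays marked.

\paragraph{Two and three dimensions.}
The two sweeps are classical~\cite{KLP75,GBT84}. We recall them for
completeness.

\begin{lemma} \label{L7}
For $j \in \{2,3\}$, dominance detection for a normalized instance of size
$m \leq n$ in $\RR^j$ takes $O(m\Phi_j)$ time.
\end{lemma}
\begin{proof}
Scan the points in increasing order of the last coordinate. For $j=2$ it is
enough to remember the smallest first coordinate of a red point seen so far.

For $j=3$, project onto the first two coordinates, and maintain the minimal
elements among the red points seen so far. Store them by first coordinate in
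a van Emde Boas tree~\cite{vEB77}, which supports insertions, deletions, and
predecessor and successor searches in $O(\log{L})$ time each. The second
coordinates of the stored points decrease from left to right, so a new point
dominates some stored point if and only if it dominates its predecessor.
This test decides each blue point. A red point that dominates no stored
point is inserted, and its successors are deleted for as long as they
dominate it. There are $O(m)$ operations in all.
\end{proof}

\paragraph{Correctness.}

\begin{lemma} \label{L8}
A blue point is marked if and only if it dominates a red point.
\end{lemma}
\begin{proof}
We use induction on the dimension, starting from Lemma~\ref{L7}. A blue
point in a high part dominates a red point, by property (a). A point marked
in a recursive call dominates a red point in the coordinates of that call,
and by property (b) also in the two deleted coordinates.

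Conversely, let $(p,q)$ be a dominating pair. If $p$ and $q$ are in the same
part, then this part has a point of each color. Since $K=1$, it is high, and
$q$ is marked. Otherwise the pair occurs in a member of $\F$ by property
(c), and $q$ is marked in the corresponding call.
\end{proof}

\paragraph{Completing the proof of Theorem~\ref{T2}.}
We claim that a call on $m$ points in dimension $j$ takes $O(m\Phi_j)$ time.
For $j \in \{2,3\}$ this is Lemma~\ref{L7}. For $j \geq 4$, by induction,
the time is
\begin{equation} \label{E8}
O(mL\log^2{L})+O(mL\log^2{L} \cdot \Phi_{j-2})=O(m\Phi_j).
\end{equation}
For $d \geq 4$ we have $\Phi_d \geq L$, so the initial sorting is also
covered by the bound $O(n\Phi_d)$.

Finally, let $S$ be a set of $n$ distinct points. Rank them in each
coordinate, breaking ties by the lexicographic order, and let $\hat{x}$ be
the vector of ranks of $x \in S$. For distinct $x,y \in S$, we have
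$x \leq y$ if and only if $\hat{x}_i<\hat{y}_i$ for all $i$. For each
$x \in S$, create the red point $-2\hat{x}$ and the blue point
$-2\hat{x}-(1,\ldots,1)$. The blue point of $x$ dominates the red point of
$y$ exactly when $\hat{x}_i<\hat{y}_i$ for all $i$. Hence the maxima of $S$
correspond to the unmarked blue points. \qed

\medskip
\noindent{\bf Remark.}
A point $x \in \RR^h$ lies in the closed box with lower corner $y$ and upper
corner $z$ if and only if
\begin{equation} \label{E9}
(x,-x) \leq (z,-y) \quad \mbox{in $\RR^{2h}$.}
\end{equation}
So testing $n$ given boxes for emptiness amidst $n$ points in $\RR^h$ is a
special case of dominance detection with $d=2h$. To lower the coefficient
$1/2$ of $d$ in the exponent, one would have to spend less than one
logarithmic factor per dimension on that problem too.

\appendix

\section{Reporting the dominating pairs, and two applications}
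\label{sec:report}

\begin{theorem} \label{T3}
For any fixed $d \geq 4$, the $k$ dominating pairs of an instance of size
$n$ in $\RR^d$ can be reported in
$$ O\left(n \log^{\lfloor d/2 \rfloor -1}{n} \cdot
(\log\log{n})^{d-2}+k\right) $$
time. The algorithm is deterministic for even $d$. For odd $d$ it is always
correct, and the bound is on its expected running time.
\end{theorem}

We use two known results. First, a range tree on $m \geq 2$ points in
$\RR^d$ can be built in $O(m\log^d{m})$ time, and lists the $k$ points in a
query box or orthant in $O(\log^d{m}+k)$ time~\cite{B80}. Second, the $k$
dominating pairs of an instance of size $m$ in $\RR^3$ with presorted
coordinates can be reported in $O(m\log\log{m}+k)$ expected
time~\cite{CLP11}. The second result is needed only for odd $d$.

\begin{proof}
Normalize the input and put $K=L^d$. We first describe a recursive procedure
that lists some dominating pairs and marks some blue points. It uses the
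same $K$ in all calls, and guarantees the following:
\begin{enumerate}
\item[(i)] every marked point dominates at least $K$ red points;
\item[(ii)] every dominating pair whose blue point is unmarked is listed;
\item[(iii)] only dominating pairs are listed, each $O(1)$ times.
\end{enumerate}

In dimension $2$ or $3$, the procedure lists all pairs and marks nothing. In
dimension $3$ it uses the algorithm of~\cite{CLP11}. In dimension $2$, put
the red points in a doubly linked list, sorted by the first coordinate, and
scan all points in decreasing order of the second coordinate. Delete each
red point when it is reached. When a blue point is reached, the red points
it dominates form a prefix of the list. So the time is linear in the size of
the input and the output.

In dimension $j \geq 4$, apply Theorem~\ref{T1}, mark the blue points in the
high parts, and recurse on the members of $\F$. In each small part, build a
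range tree on a color class with fewer than $K$ points, and query it with
the points of the other color. This lists all dominating pairs in the part.
Apart from the output, it takes $O(\log^d{K})=O(L)$ time per point.

Guarantees (i)--(iii) follow by induction from properties (a)--(c). Apart
from $O(1)$ time per listed pair, the running time obeys~\eqref{E8}. So the
procedure takes $O(n\Phi_d+k)$ time.

Run the procedure on $(P,Q)$, and let $Q^*$ be the set of marked points. By
(i), $|Q^*| \leq k/K$. Run it again on $P$ and $Q^*$, with the colors
exchanged and all coordinates negated. This marks a set $P^* \subseteq P$
with $|P^*| \leq k/K$. By (ii), every dominating pair outside
$P^* \times Q^*$ has now been listed. The remaining pairs are found with a
range tree on $P^*$ in
$$ O\left(\frac{k}{K} \cdot L^d+k\right)=O(k) $$
time. A radix sort removes the duplicates in $O(n+k)$ time.
\end{proof}

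Map a closed box with lower corner $y$ and upper corner $z$ to the point
$(z,-y)$. Containment then becomes dominance, and Theorem~\ref{T3} gives the
following bound. The exponent obtained from~\cite{CLP11,ACT14} is $2h-3$.

\begin{corollary} \label{C1}
For any fixed $h \geq 2$, the $k$ nested pairs among $n$ boxes in $\RR^h$
can be reported deterministically in
$O(n\log^{h-1}{n} \, (\log\log{n})^{2h-2}+k)$ time.
\end{corollary}

The next application uses a standard reduction, as in~\cite{CLP11}. Here we
allow arithmetic and the floor function on the input coordinates.

\begin{corollary} \label{C2}
For any fixed $d \geq 4$, a closest red--blue pair in the $L_\infty$ metric
among $n$ points in $\RR^d$ can be found in
$O(n \log^{\lfloor d/2 \rfloor -1}{n} \, (\log\log{n})^{d-2})$ expected
time.
\end{corollary}
\begin{proof}
To decide whether some red--blue distance is less than $\delta>0$, sort the
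points into the half-open cubes of a grid of side $\delta$. Only equal or
touching cubes have to be compared. Consider the red points in one cube and
the blue points in an equal or touching cube. In each coordinate, the
condition $|p_i-q_i|<\delta$ either holds automatically or is a single
strict inequality. After reflections and translations this is an instance of
dominance detection, with ties broken in the opposite way. Each point occurs
in at most $3^d$ instances, so Theorem~\ref{T2} bounds the time for the
decision.

Chan's randomized reduction~\cite{Ch99} solves a minimization problem in
$O(D(n))$ expected time under two conditions. The decision problem must take
$D(n)$ time, with $D(n)/n^{c}$ increasing for some $c>0$. Also, within the
same time, the optimum must be expressible as the minimum over $O(1)$
subproblems that are smaller by a constant factor. Halving both color
classes gives four such subproblems.
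\end{proof}

\section{A nearly tight bound on the number of dominating pairs}
\label{sec:count}

\begin{theorem} \label{T4}
Let $d \geq 4$ be fixed, and put $h=\lfloor d/2 \rfloor$. For all
$t \geq 2$,
$$ \Omega\left(n \left(\frac{\log{n}}{\log\log{n}}\right)^{h-1}\right)
\leq z_d(n,t) \leq
O\left(tn \log^{h-1}{n} \cdot (\log\log{n})^{2h-2}\right). $$
\end{theorem}

The upper bound is new. The lower bound is due to Chazelle~\cite{Ch90}, as
pointed out in~\cite{CH23}. The following base case is also
known~\cite{CH23,COZ25}, and its proof is along the lines of~\cite{COZ25}.
We include both proofs to keep the theorem self-contained.

\begin{lemma} \label{L9}
A $K_{t,t}$-free dominance graph of an instance of size $m$ in $\RR^2$ or
$\RR^3$ has at most $6tm$ edges.
\end{lemma}
\begin{proof}
By appending a zero coordinate we can assume that the dimension is $3$. For
a red point $p$ and $i \in \{1,2,3\}$, let $R_i(p)$ be the list of all red
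points $p'$ with $p'_j \leq p_j$ for both $j \neq i$, sorted by the $i$th
coordinate. If $q \geq p$, then the points of $R_i(p)$ dominated by $q$ form
a prefix of this list. Call the edge $(p,q)$ \emph{thick} if this prefix has
at least $t$ points for some $i$, and \emph{thin} otherwise. At most $t-1$
blue points dominate the first $t$ points of a list, so each red point is on
at most $3(t-1)$ thick edges.

Let a blue point $q$ be joined by thin edges to the points of a set $N$. Of
any two points in $\RR^3$, one is less than or equal to the other in at
least two coordinates. Thus of any two points of $N$, one belongs to a list
of the other. For $p \in N$, each list $R_i(p)$ contains at most $t-1$
points of $N$. Therefore $\binom{|N|}{2} \leq 3(t-1)|N|$, which gives
$|N| \leq 6t$.
\end{proof}

\paragraph{The upper bound.}
Let $L=\max\{2,\lceil \log(2n) \rceil\}$. We show by induction on $j \geq 2$
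that a $K_{t,t}$-free dominance graph of an instance of size $m \leq 2n$ in
$\RR^j$ has
\begin{equation} \label{E10}
O\left(tm \, (L\log^2{L})^{\lfloor j/2 \rfloor -1}\right)
\end{equation}
edges. For $j \in \{2,3\}$ this is Lemma~\ref{L9}.

For $j \geq 4$, normalize the instance and apply Theorem~\ref{T1} with
$K=t$. By property (a), a high part would give a $K_{t,t}$, so all parts are
small. A small part with $m'$ points spans at most $tm'$ edges, so there are
at most $tm$ edges inside the parts. By property (c), every other edge
occurs in a member of $\F$. By property (b), these members are instances in
$\RR^{j-2}$ whose dominance graphs are subgraphs of the given one, and hence
are $K_{t,t}$-free. By property (d), their total size is $O(mL\log^2{L})$.
Summing the inductive bound over $\F$ gives~\eqref{E10}. Taking $j=d$ proves
the upper bound in Theorem~\ref{T4}.

\paragraph{The lower bound.}
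It is enough to treat $t=2$ and large $n$. Let $\pi_1,\ldots,\pi_{h-1}$ be
the first $h-1$ primes, and let $\Pi$ be their product. The
Halton--Hammersley set in $\RR^h$ has one point
$(k/n,\phi_1(k),\ldots,\phi_{h-1}(k))$ for each index $0 \leq k<n$, where
$\phi_i(k)$ is obtained by reflecting the base-$\pi_i$ digits of $k$ about
the radix point. Prescribing $k$ modulo a power of $\pi_i$ is the same as
confining $\phi_i(k)$ to a certain interval. Hence, if $M$ is a product of
powers of these primes, the indices in a given interval and a given residue
class modulo $M$ are exactly those of the points in some box. This is the
property of the set that is also used in~\cite{DJ09}.

Set
$$ b=\lceil \log{n} \rceil^{h-1}, \qquad g=\lceil \log{b} \rceil, \qquad
J=\left\lfloor \frac{\log(n/b)}{g\log{\Pi}} \right\rfloor
=\Theta\left(\frac{\log{n}}{\log\log{n}}\right). $$
Consider the $J^{h-1}$ distinct moduli $M=\prod_{i=1}^{h-1} \pi_i^{gj_i}$,
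where $1 \leq j_i \leq J$. Each satisfies $bM \leq n$. For each $M$, take
$\lfloor n/(bM) \rfloor$ disjoint intervals of $bM$ consecutive indices, and
split each interval into its residue classes modulo $M$. This gives at most
$n/b$ disjoint sets of $b$ indices, which together cover at least $n/2$
indices. Since $J^{h-1} \leq b$, over all moduli we obtain at most $n$ sets,
of total size at least $J^{h-1}n/2$.

Suppose that two of these sets share two indices. They must have different
moduli, say $M<M'$. The difference of the two indices is a positive multiple
of ${\rm lcm}(M,M')$, and is less than $bM$. But ${\rm lcm}(M,M')/M$ is a
$g$th power greater than $1$, so it is at least $2^g \geq b$, a
contradiction.

Thus the points and the bounding boxes of these sets have a $K_{2,2}$-free
incidence graph with at least $J^{h-1}n/2$ edges. By~\eqref{E9}, it is a
dominance graph in $\RR^{2h}$. If $d$ is odd, append a zero coordinate to
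all points. This completes the proof of Theorem~\ref{T4}. \qed

\medskip
\noindent{\bf Remark.}
Comparing the two bounds for $d=4$ shows that the factor $L\log^2{L}$ in
Theorem~\ref{T1}(d) cannot be replaced by $o(L/\log{L})$. We have not
determined the exact power of $\log\log{n}$, either there or in
Theorem~\ref{T4}.

\begin{thebibliography}{99}

\bibitem{AAL10}
P.~Afshani, L.~Arge and K.~D.~Larsen,
Orthogonal range reporting: query lower bounds, optimal structures in 3-d,
and higher-dimensional improvements,
\emph{Proc. 26th Symposium on Computational Geometry}, 2010.

\bibitem{ACT14}
P.~Afshani, T.~M.~Chan and K.~Tsakalidis,
Deterministic rectangle enclosure and offline dominance reporting on the RAM,
\emph{Proc. 41st International Colloquium on Automata, Languages, and
Programming}, 2014.

\bibitem{BCSTT21}
A.~Basit, A.~Chernikov, S.~Starchenko, T.~Tao and C.-M.~Tran,
Zarankiewicz's problem for semilinear hypergraphs,
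\emph{Forum of Mathematics, Sigma} {\bf 9} (2021), e59.

\bibitem{B80}
J.~L.~Bentley,
Multidimensional divide-and-conquer,
\emph{Communications of the ACM} {\bf 23} (1980), 214--229.

\bibitem{BKS01}
S.~B\"orzs\"onyi, D.~Kossmann and K.~Stocker,
The skyline operator,
\emph{Proc. 17th International Conference on Data Engineering}, 2001.

\bibitem{COZ25}
P.~Chalermsook, L.~Orgo and M.~Zarsav,
On geometric bipartite graphs with asymptotically smallest Zarankiewicz
numbers,
\emph{Proc. 33rd International Symposium on Graph Drawing and Network
Visualization}, 2025.

\bibitem{Ch99}
T.~M.~Chan,
Geometric applications of a randomized optimization technique,
\emph{Discrete \& Computational Geometry} {\bf 22} (1999), 547--567.

\bibitem{CH23}
T.~M.~Chan and S.~Har-Peled,
On the number of incidences when avoiding an induced biclique in geometric
settings,
\emph{Proc. 34th ACM-SIAM Symposium on Discrete Algorithms}, 2023.

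\bibitem{CLP11}
T.~M.~Chan, K.~G.~Larsen and M.~P\u{a}tra\c{s}cu,
Orthogonal range searching on the RAM, revisited,
\emph{Proc. 27th Symposium on Computational Geometry}, 2011.

\bibitem{Ch90}
B.~Chazelle,
Lower bounds for orthogonal range searching: I. The reporting case,
\emph{Journal of the ACM} {\bf 37} (1990), 200--212.

\bibitem{DJ09}
A.~Dumitrescu and M.~Jiang,
On the largest empty axis-parallel box amidst $n$ points,
arXiv preprint, 2009; \emph{Algorithmica} {\bf 66} (2013), 225--248.

\bibitem{vEB77}
P.~van Emde Boas,
Preserving order in a forest in less than logarithmic time and linear space,
\emph{Information Processing Letters} {\bf 6} (1977), 80--82.

\bibitem{EMPR20}
K.~Engel, T.~Mitsis, C.~Pelekis and C.~Reiher,
Projection inequalities for antichains,
\emph{Israel Journal of Mathematics} {\bf 238} (2020), 61--90.

\bibitem{GBT84}
H.~N.~Gabow, J.~L.~Bentley and R.~E.~Tarjan,
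Scaling and related techniques for geometry problems,
\emph{Proc. 16th ACM Symposium on Theory of Computing}, 1984.

\bibitem{KLP75}
H.~T.~Kung, F.~Luccio and F.~P.~Preparata,
On finding the maxima of a set of vectors,
\emph{Journal of the ACM} {\bf 22} (1975), 469--476.

\bibitem{NR23}
Y.~Nekrich and S.~Rahul,
4D range reporting in the pointer machine model in almost-optimal time,
\emph{Proc. 34th ACM-SIAM Symposium on Discrete Algorithms}, 2023;
arXiv:2211.03161.

\end{thebibliography}

\end{document}
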